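\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\Ol{\mathcal{O}}
\def\Hc{\mathcal{H}}
\def\Kc{\mathcal{K}}
\def\Nc{\mathcal{N}}
\def\Pc{\mathcal{P}}
\def\Tc{\mathcal{T}}
\def\Uc{\mathcal{U}}
\def\Vc{\mathcal{V}}
\def\Wc{\mathcal{W}}
\def\Xc{\mathcal{X}}
\def\Yc{\mathcal{Y}}
\def\Fat{\mathcal{F}}
\def\an{\mathrm{an}}
\def\bir{\mathrm{bir}}
\def\red{\mathrm{red}}
\def\trop{\mathrm{trop}}
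\def\ev{\mathrm{ev}}
\def\Spec{\mathrm{Spec}\,}
\def\Sym{\mathrm{Sym}}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\ra{\rightarrow}
\def\dra{\dashrightarrow}

\begin{document}

\title{Periodic divisorial points and $p$-adic Fatou sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every automorphism of a projective variety over a $p$-adic field has a non-empty Fatou set, with no assumption on the variety or on its reduction. The same holds for every surjective endomorphism of degree prime to the residue characteristic, over any complete discretely valued field of characteristic zero, and for polarized endomorphisms of any degree. We construct a periodic divisorial point on the base of the maximal rationally connected fibration, and apply a Lefschetz theorem to the part of a Berkovich skeleton lying above it. For non-uniruled varieties we also obtain periodic polydiscs at places of bad reduction.
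\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the existence of stable orbits in non-archimedean dynamics of several variables. Over $\C$, an automorphism of a projective variety can be chaotic everywhere. We show that this never happens over a $p$-adic field.
\\

We first recall the setting. Let $C$ be an algebraically closed field of characteristic zero, complete for a non-trivial non-archimedean absolute value. Let $X\subset\PP^N_C$ be a projective variety and $f:X\ra X$ a surjective endomorphism. The set $X(C)$ carries the chordal metric
\[\Delta([a],[b])=\frac{\max_{i,j}|a_ib_j-a_jb_i|}{\|a\|\,\|b\|},\qquad \|a\|=\max_i|a_i|.\]
The \emph{Fatou set} $\Fat(f)$ is the union of the open subsets of $X(C)$ on which the family $(f^j)_{j\geq0}$ is equicontinuous. Its study in higher dimension goes back to Kawaguchi and Silverman \cite{KS}.

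The complex Fatou set is empty for Latt\`es maps and for Anosov automorphisms of abelian varieties. Even for projective K3 surfaces, McMullen's question \cite{Mc} whether an automorphism of positive entropy can have a non-empty Fatou set was answered only recently, by an example of Cao \cite{Cao}. Over $C$, on the other hand, every rational function of one variable has a non-repelling fixed point, and hence a non-empty Fatou set. This is due to Benedetto, see \cite{Ben}. The argument is special to dimension one: in general $f$ may have no periodic point at all, and in the holomorphic fixed point formula a large multiplier can be compensated by a multiplier close to $1$. If $f$ extends to a projective model of $X$, then $\Fat(f)=X(C)$. The problem is thus whether $\Fat(f)$ can be empty in the presence of bad reduction. Our main result is the following.

\begin{theorem}[Theorem \ref{T:main}]\label{T1}
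Let $K\subset C$ be a complete discretely valued field, $X$ a projective variety over $K$, and $f$ a surjective endomorphism of $X$ whose degree is invertible in the residue field of $K$. Then $\Fat(f)\neq\emptyset$. In particular the Fatou set is non-empty
\begin{enumerate}
\item for every automorphism of a projective variety over a finite extension of $\Q_p$,
\item for every surjective endomorphism of a projective variety over $\C((t))$.
\end{enumerate}
\end{theorem}

The variety may be singular, and its Berkovich space may have complicated topology. For polarized endomorphisms, meaning that $f^\ast H\simeq H^{\otimes q}$ with $H$ ample and $q\geq2$, we can drop the hypotheses on both the field of definition and the degree.

\begin{theorem}[Theorem \ref{T:polarized}]\label{T2}
Every polarized endomorphism of a projective variety over $C$ has a non-empty Fatou set.
\end{theorem}

The natural first step is to look for a periodic divisorial point of the Berkovich space $X^\an$. Such a point need not exist, as the map $z\mapsto pz$ of $\PP^1$ shows. Topology alone does not produce a substitute, since the Lefschetz numbers of all the iterates on $X^\an$ can vanish, as they do for a translation of a Tate curve. We deal with the two difficulties separately, along the maximal rationally connected fibration $X\dra Y$. On the base there is a periodic point, for an arithmetic reason.

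\begin{theorem}[Theorem \ref{T:base}]\label{T3}
Let $K$ be as in Theorem \ref{T1}, and let $Y$ be a smooth projective variety over $K$ which is not uniruled. Every dominant rational map $Y\dra Y$ whose degree is invertible in the residue field has a periodic divisorial point.
\end{theorem}

Altogether the proof of Theorem \ref{T1} has three ingredients.
\begin{itemize}
\item A rational self-map of $Y$ induces a self-map of the finite set of components of a weak N\'eron model. We use twisted pluricanonical forms to find arbitrarily long orbits along which the total order of the Jacobian stays bounded. This forces a cycle along which the map is \'etale, and proves Theorem \ref{T3}.
\item Above a fixed divisorial point of $Y$, the map $f$ defines a multivalued self-map of a compact polyhedron, which is part of the skeleton of an alteration of $X$. Rational connectedness of the fibres makes its Lefschetz number non-zero. We get an affinoid with good reduction over $X$ whose Gauss point \emph{returns} to the affinoid under $f$.
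\item The affinoid itself need not be stable under $f$. We show that it nevertheless contains Fatou points, provided that a number of iterates of $f$, which can be fixed in advance, have a well defined reduction on it.
\end{itemize}

Several of these ideas have earlier sources. Weak N\'eron models were introduced into one variable dynamics by Hsia \cite{Hs}. The comparison of orders of pluricanonical forms underlies the essential skeleton of Kontsevich--Soibelman \cite{KoS} and Musta\c{t}\u{a}--Nicaise \cite{MN}, and Temkin's metrization \cite{Te}. For birational maps of varieties of non-negative Kodaira dimension, Theorem \ref{T3} is essentially the birational invariance of that skeleton, and Filip \cite{Fi} studied the resulting dynamics for K3 surfaces. Fixed point theorems on spaces of valuations were used by Favre and Jonsson \cite{FJ}. The use of Hrushovski's twisted Lang--Weil theorem to find good orbits is due to Fakhruddin \cite{Fa} and Amerik \cite{Am}.

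We do not know whether the hypothesis on the degree can be removed from Theorem \ref{T1}. It is needed only for the map induced on $Y$. We make no assertion about the density of $\Fat(f)$, or about fields of positive characteristic.
\\

Section \ref{S:charts} contains the criterion for the existence of Fatou points, and section \ref{S:skeleta} the fixed point argument. In section \ref{S:base}, which is independent of these two arguments, we prove Theorem \ref{T3}. We combine them in section \ref{S:main}. Sections \ref{S:polarized} and \ref{S:bad} give the applications to polarized endomorphisms and to places of bad reduction.

\section{Reductions of iterates on smooth affinoids}\label{S:charts}

In this section we reduce the non-emptiness of $\Fat(f)$ to a condition involving finitely many iterates.

\subsection{Notation}\label{ss:notation}
Let $\Ol$ be the valuation ring of $C$ and $k$ its residue field. Varieties are geometrically integral. Morphisms between projective varieties are Lipschitz for the chordal metrics, by the functoriality of distance functions (\cite{Si} sections 2 and 3). Hence $\Fat(f)$ is independent of the projective embedding, and $\Fat(f^j)=\Fat(f)$ for $j\geq1$.

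For a variety $X$, let $X^\an$ be its analytification \cite{Ber1}, and let $\Hc(y)$ be the completed residue field at $y\in X^\an$. We write $X^\bir\subset X^\an$ for the set of absolute values on the function field. A dominant rational map $X\dra Y$ induces a continuous map $X^\bir\ra Y^\bir$. A point of $X^\bir$ is \emph{divisorial} if its residue field has transcendence degree $\dim X$ over $k$.

For a separated $\Ol$-scheme $\Uc$ of finite type, we write $\wh\Uc\subset\Uc_C^\an$ for the generic fibre of its formal completion, and $\red:\wh\Uc\ra\Uc_k$ for the reduction map. Suppose that $\Vc=\Spec B$ is smooth over $\Ol$ and that $\Vc_k=\Spec\wt B$ is irreducible (in particular non-empty). Then a unique point $x\in\wh\Vc$, the \emph{Gauss point}, reduces to the generic point of $\Vc_k$. We have
\begin{equation}\label{E:max}
|b(y)|\leq|b(x)|\in|C|\qquad\text{for all } b\in B\otimes_\Ol C,\ y\in\wh\Vc.
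\end{equation}
If $|b(x)|\leq1$, then $b$ has a reduction $\wt b\in\wt B$, which is non-zero exactly when $|b(x)|=1$. By (\ref{E:max}), a unit of $B\otimes_\Ol C$ has constant absolute value on $\wh\Vc$.

\subsection{Orbits over the residue field}
We will use the following theorem of Hrushovski, in the form of \cite{Va} Theorem 0.1.

\begin{theorem}\label{T:Hr}
Let $Z$ be a variety over $\F_q$, $Z_0\subset Z$ a dense open subset, and $\phi:Z_0\ra Z$ a dominant morphism, all defined over $\F_q$. Then there is $z\in Z_0(\overline\F_q)$ with $\phi(z)=\mathrm{Fr}_q^{\,n}(z)$ for some $n$.
\end{theorem}

Since Frobenius commutes with $\phi$, such a point is periodic and its orbit lies in $Z_0$. The next lemma follows Amerik's argument \cite{Am}. It is needed because $k$ may be countable.

\begin{lemma}\label{L:orbit}
Let $D$ be a finitely generated $k$-algebra which is a domain, and $k\subset E\subset\mathrm{Frac}\,D$ a subfield. Let $\phi:E\ra E$ be a $k$-homomorphism and $b\in E^\times$. Then there is a maximal ideal $\mathfrak n$ of $D$ such that $\phi^j(b)\in D_{\mathfrak n}^\times$ for all $j\geq0$.
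\end{lemma}
\begin{proof}
The field $E$ is finitely generated, so it is the function field of a smooth $k$-variety $Z$. Choose a dense open $Z_0\subset Z$ such that $\phi$ defines a morphism $Z_0\ra Z$, the function $b$ is a unit on $Z_0$, and $Z_0$ lies in the image of the domain of definition of $\Spec D\dra Z$. It suffices to find a point of $Z_0(k)$ whose orbit stays in $Z_0$, for then any $\mathfrak n$ above it will do.

Spread out $Z_0\subset Z$ and $\phi$ over a finitely generated subring $R_0\subset k$. We may assume that $Z_0$ and $Z$ are smooth over $R_0$ with geometrically irreducible fibres, and that $\phi$ is dominant on each fibre. Over a maximal ideal $\mathfrak a$ of $R_0$, Theorem \ref{T:Hr} gives a geometric point $\bar z$ whose orbit stays in $Z_0$. Let $V$ be a valuation ring of $k$ dominating $(R_0)_{\mathfrak a}$. It is henselian with algebraically closed residue field, so $\bar z$ lifts to $z\in Z_0(V)$. A $V$-point of $Z$ whose closed point lies in $Z_0$ is a $V$-point of $Z_0$. By induction the orbit of $z$ stays in $Z_0$.
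\end{proof}

\subsection{Homogeneous lifts}\label{ss:lifts}
For the rest of this section, $X\subset\PP^N_C$ is a \emph{normal} projective variety of dimension $n\geq1$, $f$ is a surjective endomorphism, and $L=\Ol_X(1)$. In general $f$ does not lift to the affine cone over $X$, so we replace the cone by a torsor under a larger torus.

The N\'eron--Severi group of $X$ is finitely generated and $\mathrm{Pic}^0(X)$ is an abelian variety. So $f^\ast$ is killed by a monic integral polynomial on each of them, and hence on $\mathrm{Pic}(X)$. Fix $r\geq1$ and an isomorphism
\[(f^r)^\ast L\simeq\bigotimes_{0\leq j<r}\big((f^j)^\ast L\big)^{\otimes d_j}.\]
For $\lambda=\sum_{j<r}\lambda_je_j\in\Z^r$, put $L_\lambda=\bigotimes_j((f^j)^\ast L)^{\otimes\lambda_j}$ and $R_\lambda=H^0(X,L_\lambda)$. We get isomorphisms $f^\ast L_\lambda\simeq L_{M\lambda}$ compatible with tensor products, where $Me_j=e_{j+1}$ for $j<r-1$ and $Me_{r-1}=\sum d_je_j$.

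Let $\Tc\ra X$ be the relative spectrum of $\bigoplus_\lambda L_\lambda$. It is a $\G_m^r$-torsor, and $R_\lambda$ is the space of functions of weight $\lambda$ on it. The isomorphisms above define a morphism $F_0:\Tc\ra\Tc$ over $f$. By a \emph{lift} of $f$ we mean a map $F=cF_0$ with $c\in\G_m^r(C)$. Then $F^\ast R_\lambda\subset R_{M\lambda}$. The homogeneous coordinates form a vector $\mathbf X=(X_0,\dots,X_N)$ of elements of $R_{e_0}$, and $\mathbf X\circ F^j$ is a nowhere vanishing vector of homogeneous coordinates for $f^j$.

Define
\[\nu=\big(\|\mathbf X\circ F_0^j\|\big)_{0\leq j<r}:\ \Tc^\an\longrightarrow\R_{>0}^r.\]
As $\mathbf X\circ F_0^j$ has weight $e_j$, we have $\nu(ca)=|c|\,\nu(a)$. For $P\in R_\lambda$, the function $|P|/\nu^\lambda$ is the pullback of a function on $X^\an$, which we denote by $|P|_\nu$.

\subsection{Recurrent charts}

\begin{definition}\label{D:chart}
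A \emph{recurrent chart of depth $m$} for $f$ consists of a smooth affine $\Ol$-scheme $\Vc$ with irreducible special fibre and a morphism $g:\Vc_C\ra X$, \'etale on a dense open subset, such that
\begin{enumerate}
\item for $0\leq j\leq m$, the map $f^j\circ g$ extends to a morphism $\Vc\ra\PP^N_\Ol$;
\item the Gauss point $x$ of $\Vc$ satisfies $f(g(x))\in g(\wh\Vc)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P:criterion}
If $f$ has a recurrent chart of depth $m=n+r$, then $\Fat(f)\neq\emptyset$.
\end{proposition}
\begin{proof}
Choose $y\in\wh\Vc$ with $g(y)=f(g(x))$. After replacing $\Vc=\Spec B$ by an affine neighbourhood of $\red(y)$, we can write $f^j\circ g=[w_j]$ for $j\leq m$, where $w_j\in B^{N+1}$ has a coordinate equal to $1$. In particular the bundles $g^\ast(f^j)^\ast L$ are trivial for $j<r$, so $g$ lifts to a morphism $z:\Vc_C\ra\Tc$.
\\

\textbf{Normalization.} Let $F$ be any lift of $f$. For $j\leq m$, the vector $\mathbf X\circ F^j\circ z$ is the product of $w_j$ and a unit of $B\otimes_\Ol C$. Hence
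\begin{equation}\label{E:const}
u_j:=\|\mathbf X\circ F^j\circ z\|\quad\text{is constant on $\wh\Vc$, with value in $|C^\times|$, for }j\leq m.
\end{equation}
Since $r\leq m$, this shows that $\nu\circ z$ and $\nu\circ F_0\circ z$ are constant on $\wh\Vc$. Multiplying $z$ by a constant, and then choosing the lift $F$ suitably, we arrange that $\nu\circ z=\nu\circ F\circ z=(1,\dots,1)$ on $\wh\Vc$. For every $\lambda$ and every $P\in R_\lambda$ we then have
\begin{equation}\label{E:key}
|(P\circ F\circ z)(x)|=|P|_\nu(f(g(x)))=|P|_\nu(g(y))=|(P\circ z)(y)|\leq|(P\circ z)(x)|.
\end{equation}
Taking $P=X_i\circ F^j$ gives $u_{j+1}(x)=u_j(y)\leq u_j(x)$. Now $u_0=1$. By (\ref{E:max}) and (\ref{E:const}), we obtain on $\wh\Vc$
\begin{equation}\label{E:uj}
u_j\leq1\ \text{ for all }j,\qquad u_j=1\ \text{ for }j\leq m.
\end{equation}

\textbf{Reduction.} Let $R_\lambda^+=\{P\in R_\lambda\,:\,|(P\circ z)(x)|\leq1\}$ and $D=\wt B[T_0^{\pm1},\dots,T_{r-1}^{\pm1}]$. Let $A\subset D$ be the image of the ring homomorphism
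\[\bigoplus_\lambda R_\lambda^+\longrightarrow D,\qquad P\in R^+_\lambda\longmapsto\overline P:=\wt{P\circ z}\cdot T^\lambda.\]
Its kernel is spanned by the homogeneous $P$ with $|(P\circ z)(x)|<1$. By (\ref{E:key}), $F^\ast$ induces a $k$-algebra endomorphism $\phi$ of $A$.

The ring $A$ need not be noetherian, but it is a domain of transcendence degree at most $n+r=m$ over $k$. The ideals $\mathfrak p_j=\ker\phi^j$ form an increasing chain of primes, and a strict inclusion $\mathfrak p_j\subsetneq\mathfrak p_{j+1}$ lowers the transcendence degree of the quotient. So $\mathfrak p_j=\mathfrak p_{j+1}$ for some $j\leq m$. As $\mathfrak p_{j+1}=\phi^{-1}(\mathfrak p_j)$ for all $j$, the chain is constant from there on. Thus $\mathfrak p_m=\mathfrak p_{m+1}$, which means that $\phi$ is \emph{injective} on $\phi^m(A)$. It therefore extends to an endomorphism of the field $E=\mathrm{Frac}\,\phi^m(A)$.

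Since $u_m(x)=1$, there is an index $i$ with $b:=\phi^m(\overline{X_i})\neq0$. Up to a monomial in $T$, the element $\phi^j(b)$ is the reduction of $X_i\circ F^{m+j}\circ z$. By Lemma \ref{L:orbit}, there is a point $v\in\Vc(k)$ at which none of these reductions vanishes. Together with (\ref{E:uj}), this shows that
\[u_j=1\quad\text{on }\red^{-1}(v),\text{ for all }j\geq0.\]

\textbf{Equicontinuity.} The residue class $\red^{-1}(v)$ is an open polydisc, so it contains a $C$-point at which $g$ is \'etale. Choose a small closed polydisc $W$ around that point, whose $C$-points are mapped by $g$ homeomorphically onto an open subset of $X(C)$. The coordinates of $\mathbf X\circ F^j\circ z$ are analytic functions bounded by $1$ on $W$. So they are Lipschitz, with a constant $c$ depending only on the radius of $W$. Since $u_j=1$ on $W$, we get
\[\Delta\big(f^j(g(a)),f^j(g(a'))\big)\leq c\,\|a-a'\|\qquad\text{for all }a,a'\in W(C),\ j\geq0.\]
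Hence $g(W(C))\subset\Fat(f)$.
\end{proof}

\section{Fixed points on polystable skeleta}\label{S:skeleta}

We now construct recurrent charts. Let $X\subset\PP^N_C$ be a projective variety of dimension $n$, with a surjective endomorphism $f$. Throughout this section we assume given
\begin{itemize}
\item a dominant rational map $h:X\dra Y$ whose geometric generic fibre is integral and birational to a smooth projective rationally connected variety,
\item a dominant rational map $\psi:Y\dra Y$ with $h\circ f=\psi\circ h$,
\item a divisorial point $\eta\in Y^\bir$ with $\psi(\eta)=\eta$.
\end{itemize}
We allow $Y$ to be a point, and $h$ to be birational. Let $X^\bir_\eta$ be the fibre of $X^\bir$ over $\eta$. It is non-empty and stable under $f$. If $U\subset X$ is a dense open subset on which $h$ is defined, we write $U_\eta\supset X^\bir_\eta$ for the fibre of $U^\an$ over $\eta$.

Cohomology means sheaf cohomology of topological spaces, with coefficients in $\Q$. Recall that $H^\ast(Z/G)=H^\ast(Z)^G$ when a finite group $G$ acts on a Hausdorff space $Z$.

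\subsection{Rationally connected fibres}

\begin{lemma}\label{L:acyclic}
The space $U_\eta$ is connected. For every subset $Z\subset X^\bir_\eta$ and every $i>0$, the restriction map $H^i(U_\eta)\ra H^i(Z)$ is zero.
\end{lemma}
\begin{proof}
Let $U_0$ be the generic fibre of $U\ra Y$. For a scheme $V$ of finite type over $C(Y)$, write $V_\eta$ for the analytification of $V\otimes_{C(Y)}\Hc(\eta)$. Then $U_\eta=(U_0)_\eta$, and this space is connected because $U_0$ is geometrically connected.

Consider the rational curves joining a fixed general point of the geometric generic fibre to a variable point (\cite{Ko} IV.3). They give an integral $C(Y)$-scheme $V$ of finite type, an open subset $\Omega\subset V\times\PP^1$ containing $V\times\{0,\infty\}$, and a morphism $\ev:\Omega\ra U_0$, such that $\ev_0:V\ra U_0$ is dominant and the image of $\ev_\infty$ is a closed point. Replacing $V$ by a subscheme, we may assume that $\ev_0$ is generically finite. Passing to a Galois closure and shrinking, we may assume that it is a finite \'etale Galois cover of a dense open subset $U_1\subset U_0$.

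For $v\in V_\eta$ and $\rho\in[0,\infty]$, consider the point of $\PP^{1,\an}_{\Hc(v)}$ given by the Gauss norm of radius $\rho$. It depends continuously on $(v,\rho)$. It also lies in $\Omega_\eta$: this is clear for $\rho=0,\infty$, and otherwise it lies over the generic point of $\PP^1_{\Hc(v)}$. So $\ev_0:V_\eta\ra U_\eta$ is homotopic to $\ev_\infty$, which has finite image. Thus $\ev_0^\ast=0$ on $H^i(U_\eta)$.

The space $(U_1)_\eta$ is the quotient of $V_\eta$ by the Galois group, so $H^i((U_1)_\eta)\ra H^i(V_\eta)$ is injective. Hence every class in $H^i(U_\eta)$ vanishes on $(U_1)_\eta$, which contains $Z$.
\end{proof}

\subsection{Polystable skeleta}\label{ss:skeleta}
A \emph{standard} $\Ol$-scheme $\Pc$ is a finite product of schemes of the form
\[\Spec\Ol[t_0,\dots,t_a]/(t_0\cdots t_a-\varpi),\qquad0\neq\varpi\in\Ol.\]
Write $t=(t_i)$ for the list of all its coordinates. The map $\trop=(-\log|t_i|)_i$ sends $\wh\Pc$ onto a product of simplices $\Pi$. The generic fibre $\Pc_C$ is isomorphic to a torus. For $\rho\in\Pi$, let $\gamma_\rho$ be its monomial point with $\trop(\gamma_\rho)=\rho$.

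We call an $\Ol$-scheme \emph{polystable} if, locally for the \'etale topology, it is \'etale over a standard scheme. Every integral flat proper $\Ol$-scheme admits an alteration which is polystable, by Adiprasito--Liu--Pak--Temkin \cite{ALPT}. For schemes defined over a complete discrete valuation ring this is de Jong's theorem (\cite{dJ} Theorem 6.5).

Let $\Xc$ be integral, proper and polystable. By Berkovich (\cite{Ber2} Theorems 5.2 and 5.4, and the construction in section 5; see also \cite{Ber3}), there are a compact polyhedron $S\subset\Xc_C^\bir$, the skeleton, and a continuous retraction $\tau:\Xc_C^\an\ra S$ with the following properties.
\begin{enumerate}
\item[(S1)] The point $\red(\tau(y))$ is the generic point of the stratum of $\Xc_k$ containing $\red(y)$. In particular it is a generization of $\red(y)$. If $\Sigma\subset\Xc_k$ is stable under generization, then $S\cap\red^{-1}(\Sigma)$ is a union of closed cells of $S$, hence a compact polyhedron.
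\item[(S2)] For each $y\in\Xc_C^\an$ there are \'etale morphisms $\Xc\leftarrow\Uc\ra\Pc$, with $\Uc$ affine and $\Pc$ standard, and a point $y'\in\wh\Uc$ above $y$, such that the following holds. Each $\gamma_\rho$ has exactly one preimage $\sigma(\rho)$ in $\wh\Uc$, and $\tau(y)$ is the image of $\sigma(\trop(y'))$.
\end{enumerate}

\subsection{Symmetric products}
The map $f$ does not lift to an alteration, so we need a fixed point theorem for multivalued maps. Let $S$ be a compact polyhedron and $\Sym^\delta S=S^\delta/\mathfrak S_\delta$. Define
\[\mathrm{tr}:H^\ast(S)\longrightarrow H^\ast(\Sym^\delta S)=H^\ast(S^\delta)^{\mathfrak S_\delta},\qquad a\longmapsto\sum_i\mathrm{pr}_i^\ast a.\]

\begin{theorem}[Maxwell \cite{Ma}]\label{T:Maxwell}
Let $\Theta:S\ra\Sym^\delta S$ be continuous. If
\[\sum_i(-1)^i\,\mathrm{Trace}\big(\Theta^\ast\circ\mathrm{tr}\mid H^i(S)\big)\neq0,\]
then some $s\in S$ is one of the $\delta$ points of $\Theta(s)$.
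\end{theorem}

\subsection{Existence of recurrent charts}

\begin{theorem}\label{T:charts}
Under the assumptions of this section, $f$ has a recurrent chart of depth $m$ for every $m$.
\end{theorem}
\begin{proof}
\textbf{The model.} Let $e=\dim Y$. Since $\eta$ is divisorial, there are $v_1,\dots,v_e\in C(Y)$ such that $\eta$ restricts to the Gauss norm on $C(v_1,\dots,v_e)$. This norm has finitely many extensions to $C(Y)$. By weak approximation, there is $w\in C(Y)$ with $|w|\leq1$ at $\eta$ and $|w|>1$ at the other extensions. Let $\Xc_0$ be the closure of the image of
\[(\mathrm{id},f,\dots,f^m,\ v_1\circ h,\dots,v_e\circ h,\ w\circ h):\ X\dra(\PP^N_\Ol)^{m+1}\times(\PP^1_\Ol)^e\times\PP^1_\Ol.\]
Let $\Xc\ra\Xc_0$ be a polystable alteration, with skeleton $S$ and retraction $\tau$. Let $g:\Xc_C\ra X$ be the projection, and $\delta$ its degree. Fix a smooth dense open $U\subset X$ on which $h$ is defined, such that $U'=g^{-1}(U)$ is finite \'etale over $U$.

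A point $y\in U'^{\,\an}$ lies over $\eta$ if and only if $\red(y)$ maps to the generic point of $(\PP^1_k)^e$, and to a point other than $\infty$ in the last factor. This condition is stable under generization. By (S1), the set $S_\eta$ of points of $S$ over $\eta$ is a non-empty compact polyhedron, and $\tau$ maps $g^{-1}(U_\eta)$ into $S_\eta$.
\\

\textbf{The fixed point.} Let $U''\ra U$ be a Galois closure of $U'\ra U$, and let $p_1,\dots,p_\delta$ be the $U$-morphisms $U''\ra U'$. On the preimage of $U_\eta$ in $U''^{\,\an}$, the unordered tuple $(\tau\circ p_1,\dots,\tau\circ p_\delta)$ is continuous and Galois invariant. It descends to a continuous map
\[\theta:U_\eta\longrightarrow\Sym^\delta S_\eta,\]
and the points of $\theta(u)$ are the $\tau(y)$ with $g(y)=u$. Since $Z=f(g(S_\eta))$ is contained in $X_\eta^\bir\subset U_\eta$, we can define
\[\Theta=\theta\circ f\circ g:\ S_\eta\longrightarrow\Sym^\delta S_\eta.\]
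The operator $\Theta^\ast\circ\mathrm{tr}$ factors through $H^\ast(U_\eta)\ra H^\ast(Z)$. By Lemma \ref{L:acyclic}, it vanishes in positive degrees, and in degree zero its image consists of constants. It sends $1$ to $\delta$. So the Lefschetz number is $\delta\neq0$, and Theorem \ref{T:Maxwell} gives a point $y\in\Xc_C^\an$ with
\[g(y)=f\big(g(\tau(y))\big).\]

\textbf{Rationality.} The point $\tau(y)$ may have irrational coordinates, in which case we have to move it. Choose $\Xc\leftarrow\Uc\ra\Pc$ as in (S2), and write $g$ also for the map $\Uc_C\ra X$. We have just shown that
\[\Pi_0=\big\{\rho\in\Pi\ :\ \text{some }y'\in\wh\Uc\text{ satisfies }\trop(y')=\rho\text{ and }g(y')=f(g(\sigma(\rho)))\big\}\]
is non-empty. We claim that it contains a point with coordinates in $\Lambda=\log|C^\times|$.

For a complete algebraically closed extension $C'$ of $C$, consider the following condition on a point $c\in\Pc(C')$:
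\begin{quote}
$(\ast)$\quad there exist $a,a'\in\Uc(\Ol_{C'})$ with $t(a)=c$, with $|t_i(a')|=|t_i(a)|$ for all $i$, and with $g(a')=f(g(a))$.
\end{quote}
By quantifier elimination for algebraically closed valued fields, $(\ast)$ is equivalent to a finite Boolean combination of inequalities $|P(c)|\leq|Q(c)|$. Here $P,Q$ are polynomials over $C$, and the combination is independent of $C'$.

The point $\gamma_\rho$ satisfies this combination if and only if $\rho\in\Pi_0$. Indeed, let $\rho\in\Pi_0$, with $y'$ as in the definition. Then $\Hc(\sigma(\rho))$ and $\Hc(y')$ are both valued extensions of $\Hc(g(y'))$. Embedding them compatibly into some $C'$ gives points $a,a'$ as in $(\ast)$, with $t(a)$ lying over $\gamma_\rho$. Conversely, suppose that $(\ast)$ holds for a point $c$ over $\gamma_\rho$. Then $a$ lies over $\sigma(\rho)$, by the uniqueness in (S2), and the image of $a'$ in $\wh\Uc$ is the required $y'$.

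If $P$ is non-zero on $\Pc_C$, then $\log|P(\gamma_\rho)|$ is the maximum of finitely many affine functions of $\rho$, with integral slopes and constant terms in $\Lambda$. So $\Pi_0$ is a finite Boolean combination of half-spaces defined by such functions. As $\Lambda$ is a dense $\Q$-subspace of $\R$, the claim follows.
\\

\textbf{The chart.} Let $\rho\in\Pi_0$ have coordinates in $\Lambda$, and choose $c\in\Pc(\Ol)$ with $\trop(c)=\rho$. Let $\mathbb T\simeq\G^n_{m,\Ol}$ be the torus obtained from $\Pc$ by replacing each $\varpi$ by $1$. Multiplication by $c$ is a morphism $\mathbb T\ra\Pc$, and it is an isomorphism on generic fibres. It identifies $\wh{\mathbb T}$ with $\trop^{-1}(\rho)$, and the Gauss point of $\mathbb T$ with $\gamma_\rho$. Put
\[\Vc=\Uc\times_\Pc\mathbb T.\]
This scheme is affine and \'etale over $\mathbb T$, and $\wh\Vc=\{y'\in\wh\Uc\,:\,\trop(y')=\rho\}$. The generic points of $\Vc_k$ correspond bijectively to the points of $\wh\Vc$ above $\gamma_\rho$. So $\Vc_k$ is irreducible, and the Gauss point of $\Vc$ is $\sigma(\rho)$.

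The map $g:\Vc_C\ra X$ is \'etale over $U$. Condition (1) of Definition \ref{D:chart} holds because $\Vc$ maps to $\Xc_0$, and condition (2) holds because $\rho\in\Pi_0$.
\end{proof}

\begin{corollary}\label{C:fibration}
Let $X,f,h,\psi$ be as at the beginning of this section. If $\psi$ has a periodic divisorial point, then $\Fat(f)\neq\emptyset$.
\end{corollary}
\begin{proof}
We may assume that $n\geq1$ and, passing to an iterate, that the point is fixed. The map $f$ lifts to an endomorphism $f'$ of the normalization $X'$ of $X$, and $\Fat(f')\neq\emptyset$ by Theorem \ref{T:charts} and Proposition \ref{P:criterion}. The morphism $X'\ra X$ is Lipschitz, and it is an open immersion on a dense Zariski open subset. This subset meets $\Fat(f')$, and the image of the intersection is contained in $\Fat(f)$.
\end{proof}

\section{Non-uniruled varieties}\label{S:base}

In this section $K\subset C$ is a complete discretely valued field, with valuation ring $\Ol_K$. Our aim is the following precise form of Theorem \ref{T3}.

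\begin{theorem}\label{T:base}
Let $Y$ be a smooth projective variety over $K$ which is not uniruled. Let $\psi:Y\dra Y$ be a dominant rational map whose degree is invertible in $k$. After a finite extension of $K$, there are a smooth separated $\Ol_K$-model $\Nc$ of $Y$ with geometrically irreducible special fibre, and an open subscheme $\Wc\subset\Nc$ meeting the special fibre, such that an iterate of $\psi$ extends to an \'etale morphism $\Wc\ra\Nc$.

In particular, $\psi$ has a periodic divisorial point in $Y_C^\bir$.
\end{theorem}

The last assertion follows from the first, by considering the point above the generic point of $\Nc_k$. We may assume that $e=\dim Y\geq1$. Until the end of the proof, analytic spaces are taken over $K$.

\subsection{Weak N\'eron models}
Fix an embedding $Y\subset\PP^M_K$. Choose a flat projective model $\Yc$ of $Y$ on which $\Ol_Y(1)$ and the canonical bundle extend to line bundles $\mathcal A$ and $\Kc$. By the reduced fibre theorem \cite{BLR2}, after a finite extension of $K$ and a normalization, $\Yc$ is normal with geometrically reduced special fibre. It is then smooth at the generic points of its special fibre.

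N\'eron's smoothening (\cite{BLR} 3.1, Theorem 3) is a sequence of blow-ups of $\Yc$ with centres in the non-smooth loci. The smooth locus of the resulting scheme is a weak N\'eron model of $Y$. Let $E_1,\dots,E_s$ be the components of the special fibre of this model. After an unramified extension of $K$, they are geometrically irreducible. Let $\pi$ be a uniformizer of $K$.

Let $\Nc_i$ be the smooth model obtained by deleting all the components except $E_i$, and let $\xi_i\in Y^\bir$ be the discrete absolute value defined by $E_i$. The absolute values defined by the components of the special fibre of $\Yc$ are among the $\xi_i$.

By the weak N\'eron mapping property (\cite{BLR} 3.5, Proposition 3), for each $i$ there is an index $\alpha(i)$ such that $\psi$ extends to a morphism from a neighbourhood of the generic point of $E_i$ to $\Nc_{\alpha(i)}$. Let $a_i\in\Z_{\geq0}$ be the order of its Jacobian along $E_i$. The morphism is \'etale at the generic point of $E_i$ exactly when $a_i=0$, and it then sends that point to the generic point of $E_{\alpha(i)}$. So it suffices to find \emph{a cycle of $\alpha$ on which all the $a_i$ vanish}.

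\subsection{Norms of pluricanonical forms}
For an effective divisor $D$ on $Y$, let $V_l(D)=H^0(Y,lK_Y+D)$, viewed as a space of rational $l$-canonical forms. For a rational $l$-canonical form $\omega$ we use two kinds of norms. The first is
\[\|\omega\|_i=|(\omega/\omega_0^{\otimes l})(\xi_i)|,\]
where $\omega_0$ generates $\Omega^e_{\Nc_i/\Ol_K}$ at the generic point of $E_i$. The second is the norm $|\omega|_\Kc(x)$ at a point $x\in Y^\bir$, for the metric defined by $\Kc^{\otimes l}$.

In the next lemma all constants are positive and independent of $l$ and $\omega$. Beyond the data fixed above, they depend only on the indicated arguments.

\begin{lemma}\label{L:estimates}
There are constants $c_1,c_2$ with the following properties.
\begin{enumerate}
\item For $\omega\in V_l(D)$, we have $\|\psi^\ast\omega\|_i\leq c(D)\,|\pi|^{la_i}\,\|\omega\|_{\alpha(i)}$.
\item For $\omega\in V_l(D)$ and $x\in Y^\bir$, we have $|\omega|_\Kc(x)\leq c(D,x)\,c_1^l\,\max_i\|\omega\|_i$.
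\item For all $i$ and all $j\geq1$, there is $x_{ij}\in Y^\bir$ such that $|(\psi^j)^\ast\omega|_\Kc(x_{ij})\geq c_2^l\,\|\omega\|_i$ for every rational $l$-canonical form $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The point $y=\psi(\xi_i)$ has a centre on the special fibre of $\Nc_{\alpha(i)}$. Choose an affine neighbourhood $\Vc$ of this centre on which $\Omega^e_{\Vc/\Ol_K}$ has a generator $\omega_0$. By the definition of $a_i$,
\[\|\psi^\ast\omega\|_i=|\pi|^{la_i}\,|(\omega/\omega_0^{\otimes l})(y)|.\]
Let $b\neq0$ be a function on $\Vc_K$ in the ideal of $D$. Then $b\,\omega/\omega_0^{\otimes l}$ is regular on $\Vc_K$, so its absolute value at $y$ is at most its absolute value at $\xi_{\alpha(i)}$. As $y\in Y^\bir$, we have $b(y)\neq0$, and (1) follows.

(2) Choose a non-zero section $b$ of some $\Ol_Y(d)$ which vanishes on $D$. Then $b\,\omega$ is a section of $\Kc^{\otimes l}\otimes\mathcal A^{\otimes d}$ over $Y$. Since $\Yc$ is normal, its norm attains its maximum at a point defined by a component of the special fibre, hence at one of the $\xi_i$. Moreover $b(x)\neq0$, and $|\omega|_\Kc(\xi_i)/\|\omega\|_i$ is the $l$-th power of a constant depending only on $i$. We let $c_1$ be the largest of these constants.

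(3) View $K(Y)$ as a finite extension of itself through $\psi^j$. The local degrees of the extensions of $\xi_i$ add up to $(\deg\psi)^j$. So one of these extensions, which we call $x=x_{ij}$, has local degree invertible in $k$.

Let $v_1,\dots,v_e$ be \'etale coordinates on $\Nc_i$ at the generic point of $E_i$, and put $v'_a=v_a\circ\psi^j$. We claim that the derivations $\partial/\partial v'_a$ of $K(Y)$ preserve the valuation ring of $x$. Let $O\subset O'$ be the completed valuation rings of $\xi_i$ and $x$. The derivation $\partial=\partial/\partial v_a$ preserves $O$ and kills its uniformizer $\pi$. The extension is tame, so $O'=O_1[\varpi]$, where $O_1$ is finite \'etale over $O$ and $\varpi^d=\epsilon\pi$, with $\epsilon\in O_1^\times$ and $d$ invertible in $O$. The unique extension of $\partial$ preserves $O_1$, and $\partial\varpi=\varpi\,\partial\epsilon/(d\epsilon)\in O'$. This proves the claim.

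Put $dv'=dv'_1\wedge\dots\wedge dv'_e$. By the claim, if $z_1,\dots,z_e\in K(Y)$ have absolute value at most $1$ at $x$, then $dz_1\wedge\dots\wedge dz_e=J\,dv'$ with $|J(x)|\leq1$. Hence
\[|dv'|_\Kc(x)\geq|dz_1\wedge\dots\wedge dz_e|_\Kc(x).\]
Now $Y^\an$ is covered by its intersections with the $M+1$ standard closed unit polydiscs of $\PP^M$. On each of these compact sets, take the maximum of the right hand side over all $e$-tuples of affine coordinates. This is a continuous positive function, since $Y$ is smooth. So $|dv'|_\Kc(x)\geq c_2$, for a constant $c_2>0$ independent of $i$ and $j$.

Finally, write $\omega=b\,(dv_1\wedge\dots\wedge dv_e)^{\otimes l}$. Then
\[|(\psi^j)^\ast\omega|_\Kc(x)=|b(\xi_i)|\cdot|dv'|_\Kc(x)^l\geq c_2^l\,\|\omega\|_i.\qedhere\]
\end{proof}

\subsection{\'Etale cycles}

\begin{proof}[Proof of Theorem \ref{T:base}]
Since $Y$ is not uniruled, $K_Y$ is pseudo-effective by \cite{BDPP}. Hence there is an effective ample divisor $D_0$ such that $V_l(D_0)\neq0$ for all $l\geq1$ (\cite{Na} V.1.4). Both facts are insensitive to the base field of characteristic zero. Let $D_{j+1}$ be the closure of the pullback of $D_j$ to the domain of definition of $\psi$. The complement of that domain has codimension at least two, so
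\[\psi^\ast V_l(D_j)\subset V_l(D_{j+1})\qquad\text{for all }l.\]

Fix $j\geq1$, and put
\[A_j=\min_i\big(a_i+a_{\alpha(i)}+\dots+a_{\alpha^{j-1}(i)}\big).\]
Let $0\neq\omega\in V_l(D_0)$. Applying Lemma \ref{L:estimates} (1) $j$ times gives
\[\max_i\|(\psi^j)^\ast\omega\|_i\leq c(j)\,|\pi|^{lA_j}\max_i\|\omega\|_i.\]
On the other hand, part (3), together with part (2) for $D_j$ and the finitely many points $x_{ij}$, gives
\[\max_i\|(\psi^j)^\ast\omega\|_i\geq c'(j)\,(c_2/c_1)^l\max_i\|\omega\|_i.\]
Here $c(j)$ and $c'(j)$ are positive and independent of $l$. Taking $l$-th roots and letting $l\ra\infty$, we find
\[|\pi|^{A_j}\geq c_2/c_1.\]
The right hand side does not depend on $j$, so the sequence $A_j$ is bounded. If every cycle of $\alpha$ contained an index $i$ with $a_i\geq1$, then $A_j$ would tend to infinity. Hence the $a_i$ vanish on some cycle, and we take $\Nc=\Nc_i$ for an index $i$ in that cycle.
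\end{proof}

\begin{remark}
The periodic point need not exist if the map is defined only over $C$. Let $Y^\an=\G_m^\an/q^\Z$ be a Tate curve, and let $\psi$ be the translation by an element $a\in C^\times$ with $\log|a|/\log|q|\notin\Q$. Then $\psi$ covers an irrational rotation of the circle $\R/\Z\log|q|$, so it has no periodic point in $Y^\an$.
\end{remark}

\section{Arbitrary projective varieties}\label{S:main}

We now put the previous sections together. Recall that a projective variety $X$ in characteristic zero has a maximal rationally connected fibration $h:X\dra Y$, with $Y$ smooth and projective (\cite{Ko} IV.5, applied to a resolution of $X$). Its geometric generic fibre is as required in section \ref{S:skeleta}, and $Y$ is not uniruled by \cite{GHS}. By the universal property, a surjective endomorphism $f$ of $X$ induces a dominant rational map $\psi:Y\dra Y$ with $h\circ f=\psi\circ h$.

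\begin{theorem}\label{T:main}
Assume that $X$ and $f$ are defined over a complete discretely valued field $K\subset C$. If $\deg\psi$ is invertible in $k$, then $\Fat(f)\neq\emptyset$. This applies in particular when $\deg f$ is invertible in $k$.
\end{theorem}
\begin{proof}
After a finite extension of $K$, the variety $Y$ and the maps $h$ and $\psi$ are defined over $K$. By Theorem \ref{T:base}, $\psi$ has a periodic divisorial point. So $\Fat(f)\neq\emptyset$ by Corollary \ref{C:fibration}.

For the last assertion we check that $\deg\psi$ divides $\deg f$. The extension $f^\ast C(X)/\psi^\ast C(Y)$ is regular, so it is linearly disjoint from the finite extension $C(Y)/\psi^\ast C(Y)$. The compositum $C(Y)\cdot f^\ast C(X)$ is therefore a subfield of $C(X)$ of degree $\deg\psi$ over $f^\ast C(X)$.
\end{proof}

\section{Application to polarized endomorphisms}\label{S:polarized}

For polarized endomorphisms the base of the fibration is known explicitly, and this replaces section \ref{S:base}.

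\begin{theorem}\label{T:polarized}
Let $f$ be a polarized endomorphism of a projective variety $X$ over $C$. Then $\Fat(f)\neq\emptyset$.
\end{theorem}
\begin{proof}
By Meng--Zhang (\cite{MZ} Proposition 1.6, applied to the normalization of $X$), the base of the maximal rationally connected fibration has a normal projective model $Y$ with the following properties. The map $\psi$ is a polarized endomorphism of $Y$, and there is a finite surjection $A\ra Y$, \'etale in codimension one, from an abelian variety. For a suitable such cover, $\psi$ lifts to an endomorphism $\beta$ of the variety $A$ (\cite{NZ} Lemma 2.12). By Corollary \ref{C:fibration}, it suffices to find a divisorial point of $A$ fixed by $\beta$. This is trivial if $\dim A=0$.

Otherwise $\beta$ is polarized, so its linear part minus the identity is an isogeny, and $\beta$ has a fixed point. Taking that point as the origin makes $\beta$ an isogeny. By Raynaud's uniformization (\cite{BL} section 1), $A^\an$ contains a canonical compact analytic subgroup of dimension $\dim A$, which is stable under endomorphisms and is the generic fibre of a smooth formal group with semi-abelian special fibre $\wt A$. A non-zero multiple of the identity factors through $\beta$, so $\beta$ is surjective on $\wt A$. The divisorial point above the generic point of $\wt A$ is therefore fixed.
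\end{proof}

\section{Application to places of bad reduction}\label{S:bad}

An endomorphism defined over a number field extends to a projective model at all but finitely many places. Theorems \ref{T:main} and \ref{T:polarized} apply at the remaining ones. Since algebraic points are dense in $X(\C_v)$, they give the following statement.

\begin{corollary}
Let $f$ be a surjective endomorphism of a projective variety $X$ over a number field, and let $v$ be a finite place. Assume that $f$ is an automorphism, or that $f$ is polarized, or that $v\nmid\deg f$. Then some algebraic point of $X$ has a neighbourhood in $X(\C_v)$ on which the iterates of $f$ are equicontinuous.
\end{corollary}

The $p$-adic methods of Bell--Ghioca--Tucker \cite{BGT} and Amerik \cite{Am} start from a periodic residue polydisc, which they find at a suitably chosen prime of good reduction. On a non-uniruled variety the reduction can be arbitrary.

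\begin{corollary}
Let $Y$ be a smooth projective non-uniruled variety over a finite extension of $\Q_p$. Let $\psi:Y\dra Y$ be a dominant rational map of degree prime to $p$, for instance a birational map. Then some iterate of $\psi$ restricts to an analytic automorphism of an open polydisc of dimension $\dim Y$ in $Y^\an_{\C_p}$.
\end{corollary}
\begin{proof}
Take the \'etale morphism $\Wc\ra\Nc$ of Theorem \ref{T:base}. By Theorem \ref{T:Hr}, its special fibre has a periodic closed point whose orbit lies in $\Wc$. The residue classes along this orbit are open polydiscs, and an \'etale morphism maps each of them isomorphically onto the next.
\end{proof}

\end{document}
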